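\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Heis{{\mathbb H}}
\def\Eng{{\mathbb E}}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cU{\mathcal U}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\src}[1]{[\![#1]\!]}

\begin{document}
\title[Blow-up on the Heisenberg group]{Lack of dispersion and finite time blow-up for the cubic Schr\"odinger equation on the Heisenberg group}
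\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic Schr\"odinger equation for the subLaplacian of the three-dimensional Heisenberg group has solutions which blow up in finite time, in the defocusing case as well as in the focusing one. This equation is energy-critical, and it is locally well-posed in $H^s$ for $s>2$. For every $s<2$, we find smooth compactly supported data, arbitrarily small in $H^s$, whose lifespan is arbitrarily short. The singularity is created by the concentration of an explicit wave travelling along the center of the group. The proof relies on a local energy decay estimate around this wave, which comes from the same transport phenomenon that obstructs dispersion.
\end{abstract}

\keywords{Schr\"odinger equations on nilpotent Lie groups, Obstruction to dispersion, Energy-critical equations, Blow-up}

\maketitle
\tableofcontents

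\section{Introduction}

\subsection{The Heisenberg group and its subLaplacian}
We work on the first Heisenberg group $\Heis$, realized as $\R^2_x\times\R_z$ with the left-invariant vector fields and the subLaplacian
\[
X_1=\partial_{x_1}+2x_2\partial_z,\qquad X_2=\partial_{x_2}-2x_1\partial_z,\qquad \Delta=\tfrac14(X_1^2+X_2^2).
\]

\subsubsection*{Homogeneous structure}
The dilations of $\Heis$ are $(x,z)\mapsto(rx,r^2z)$, so the homogeneous dimension is $4$. We write $H^s(\Heis)$ for the domain of $(1-\Delta)^{s/2}$.

\subsubsection*{The cubic Schr\"odinger equation}
Our subject is the Cauchy problem
\begin{equation}\label{eq:NLS}
\begin{cases}
i\partial_tU+\Delta U=\sigma|U|^2U,\\
U_{|t=0}=U_0,
\end{cases}
\end{equation}
which is called \emph{defocusing} if $\sigma=1$ and \emph{focusing} if $\sigma=-1$. It conserves the $L^2$ norm and the energy $\frac12\|(-\Delta)^{1/2}U\|_{L^2}^2+\frac\sigma4\|U\|_{L^4}^4$. The equation and its energy are both invariant under the scaling
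\begin{equation}\label{eq:scaling}
U\longmapsto \hbar^{-1}U(t/\hbar^2,x/\hbar,z/\hbar^2),\qquad\hbar>0.
\end{equation}

For $s>2$ one has $H^s\subset L^\infty$ and $\||U|^2U\|_{H^s}\le C\|U\|_{L^\infty}^2\|U\|_{H^s}$, see \cite{Fo,CRT}. The usual fixed point argument then gives a unique maximal solution $U\in C([0,T_*),H^s)$, depending continuously on $U_0$. The lifespan $T_*$ does not depend on $s$, and the solution can be continued as long as it stays bounded.

\subsection{Dispersion on nilpotent Lie groups}
On $\R^4$, where the cubic equation is also energy-critical, Strichartz estimates lead much further. Solutions with small $\dot H^1$ norm are global \cite{CW}, and so are all finite energy solutions of the defocusing equation \cite{RV}. This is one of the main reasons for seeking dispersive estimates on nilpotent groups.

Bahouri, G\'erard and Xu \cite{BGX} discovered that the linear equation on $\Heis$ has solutions which are simply translated along the center, so that it does not disperse. Weaker forms of dispersion have since been found on $\Heis$ and on other groups of step 2, see \cite{DH,BFG,BBG,BG}. The central transport was described through semiclassical measures in \cite{FF}. Benedetto \cite{Ben} carried this analysis to step 3, and obtained obstructions to Strichartz and local smoothing estimates on the Engel group.

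Such obstructions show that the Euclidean proofs break down. Our starting point is to ask whether the Euclidean theorems do. G\'erard and Grellier \cite{GG} observed that \eqref{eq:NLS} cannot have a smooth flow on the energy space, and introduced the cubic Szeg\H o equation as a model for it. Smooth solutions of that model are global. In the focusing case, Gassot constructed travelling waves of \eqref{eq:NLS} with small energy, analysed their limiting profile and studied their orbital stability \cite{Ga1,Ga2}. Random data are considered in \cite{GL} for the related Grushin operator. To our knowledge, the global existence of smooth solutions of \eqref{eq:NLS} has remained open in the defocusing case, and for small energy in both cases.

\subsection{Finite time blow-up}
Our main result answers both questions in the negative.

\begin{theorem}\label{thm:main}
Let $\sigma\in\{1,-1\}$, $s<2$ and $r>0$. There exists $U_0\in C_c^\infty(\Heis)$ with $\|U_0\|_{H^s(\Heis)}<r$ such that the solution of \eqref{eq:NLS} has lifespan $T_*<r$. As $t\to T_*$, its $L^\infty$ norm and all its $H^{s'}$ norms with $s'>1$ tend to infinity.
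\end{theorem}

Thus the defocusing energy-critical equation on $\Heis$ forms singularities, at arbitrarily small mass and energy. The range $s<2$ is optimal up to the endpoint, since for $s>2$ the lifespan is bounded from below on bounded subsets of $H^s$. For comparison, the blow-up solutions of defocusing equations on Euclidean space constructed in \cite{MRRS} are energy-supercritical.

\begin{remark}
The quotient of the Engel group $\Eng$ by its center is $\Heis$, and the projection intertwines the subLaplacians. Hence Theorem \ref{thm:main} also gives blow-up from small data in $C_c^\infty$ on the quotient of $\Eng$ by a lattice of its center. We make no claim about $\Eng$ itself.
\end{remark}

\subsection{Travelling waves and description of the singularity}
For $\beta\in\R\setminus\{\pm1\}$, set
\[
Q_\beta(x,z)=|1-\beta^2|^{1/2}\,(|x|^2+1-iz)^{-\frac{1+\beta}2}\,(|x|^2+1+iz)^{-\frac{1-\beta}2}.
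\]
Up to a constant, these are the regularized fundamental solutions of Folland and Stein \cite{FS}. Their computation, recalled in Section \ref{subsect:waves}, shows that $Q_\beta(x,z-\beta t)$ solves the focusing equation if $|\beta|<1$ and the defocusing one if $|\beta|>1$.

\begin{theorem}\label{thm:profile}
The solution in Theorem \ref{thm:main} can be chosen so that, as $t\to T_*$,
\[
U(t,x,z)-\frac{e^{i\phi(t)}}{\lambda(t)}\,Q_\beta\Big(\frac{x}{\lambda(t)},\frac{z-z(t)}{\lambda(t)^2}\Big)
\]
converges in $\dot H^1(\Heis)$. Here $\beta$ is as close to $1$ as we wish, $\sigma(\beta-1)>0$, the functions $\phi(t)$ and $z(t)$ are real, $z(t)$ has a limit, and for some $C>0$ and $t$ close to $T_*$,
\[
|\log(T_*-t)|^{-C}\le\frac{\lambda(t)}{T_*-t}\le|\log(T_*-t)|^{C}.
\]
\end{theorem}

\subsubsection*{Comments on the proof}
The function $Q_\beta$ fails logarithmically to be square-integrable. As a consequence, the complex parameter $\zeta=\lambda e^{i\phi}$ moves almost along a straight line, and we aim it at the origin by a shooting argument. This type of concentration, and its control by a higher order energy, come from the works of Rapha\"el and Rodnianski \cite{RR}, Merle, Rapha\"el and Rodnianski \cite{MRR} and Schweyer \cite{Sch} on Euclidean critical problems.

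Two difficulties are specific to \eqref{eq:NLS}. There is no dispersion, and for $\beta>1$ the linearized energy has infinitely many directions of each sign. We deal with both through a local energy decay estimate in the sense of Kato \cite{Ka}. When $\beta$ is close to $1$, all Landau levels but one cross the travelling wave very fast and barely interact with it. On the remaining level the linearized operator, which is that of the limiting problem of \cite{Ga1}, can be analysed explicitly. We apply the resulting estimate to the time derivative of the solution, so that no approximate solution has to be constructed.

\subsection{Organization of the paper}
Section \ref{sect:preli} introduces the function spaces and the travelling waves. The linear estimates are proved in Section \ref{sect:linear}. In Section \ref{sect:modulation} we decompose the solutions which are close to a travelling wave. Theorems \ref{thm:main} and \ref{thm:profile} are proved in Section \ref{sect:blowup}.

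\section{Preliminaries on the Heisenberg group}\label{sect:preli}

\subsection{Cylindrical functions}
From now on all functions depend only on $y=|x|^2\ge0$ and $z$, a property preserved by \eqref{eq:NLS}. We normalize the Haar measure to be $dy\,dz$. Then
\[
\Delta=\partial_yy\partial_y+y\partial_z^2,\qquad|\nabla f|^2=y(|\partial_yf|^2+|\partial_zf|^2).
\]
We write $(f,g)=\int f\bar g$ and $\langle f,g\rangle=\Re(f,g)$. We also set $\|f\|_s=\|(-\Delta)^{s/2}f\|_{L^2}$, and denote by $\langle\cdot,\cdot\rangle_1$ the real scalar product of $\dot H^1=\{f\in L^4:\nabla f\in L^2\}$. Finally,
\[
D=-i\partial_z,\qquad\Lambda=y\partial_y+z\partial_z,\qquad a=y+1-iz.
\]
The Sobolev inequalities \cite{Fo} and the Hardy inequality \cite{CCR} give
\begin{equation}\label{eq:sobolev}
\|f\|_{L^4}+\||a|^{-1/2}f\|_{L^2}\lesssim\|f\|_1,\qquad
\|\varphi\|_M:=\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^4}\lesssim\|\varphi\|_1^{1/2}\|\varphi\|_3^{1/2}.
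\end{equation}
Let $S^k$ be the space of smooth functions such that $|\partial_{y,z}^\alpha\varphi|\le C_\alpha|a|^{k-|\alpha|}$ for all $\alpha$. We have $S^{-1}\subset\dot H^1\cap\dot H^3$. By \eqref{eq:sobolev}, multiplication by an element of $S^0$ is bounded on $\dot H^1$, and $\|\varphi f\|_1\lesssim\|\varphi\|_M\|f\|_1$.

\subsection{Landau levels}
Let $l_n(r)=L_n(r)e^{-r/2}$, $n\in\N$, be the Laguerre functions. The function $e^{i\eta z}l_n(2|\eta|y)$ is an eigenfunction of $-\Delta$ for the eigenvalue $(2n+1)|\eta|$, and the Plancherel formula reads
\[
f=\sum_n\int e^{i\eta z}l_n(2|\eta|y)\,\tilde f_n(\eta)\frac{d\eta}{\sqrt{2\pi}},\qquad
\|f\|_s^2=\sum_n\int\big((2n+1)|\eta|\big)^s|\tilde f_n(\eta)|^2\frac{d\eta}{2|\eta|}.
\]
A \emph{level} is a pair $j=(n,\pm)$. We associate to it
\[
d_j=\frac{\pm1}{2n+1},\qquad f_j(z)=\frac1{d_j}\int_{\pm\eta>0}e^{i\eta z/d_j}\tilde f_n(\eta)\frac{d\eta}{\sqrt{2\pi}}.
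\]
Let $L^2_+$ be the space of functions in $L^2(\R)$ with spectrum in $[0,\infty)$. The map $f\mapsto(f_j)_j$ is an isomorphism from $\dot H^1$ onto $\ell^2(L^2_+)$, and $2\|f\|_1^2=\sum_j\|f_j\|_{L^2}^2$. The operators $-\Delta$, $D$ and $\Lambda$ act on $f_j$ as $D$, $d_jD$ and $z\partial_z$ respectively. We denote by $\Pi$ the projector on the \emph{lowest level} $(0,+)$, and we write $f^\perp=f-\Pi f$.

\subsection{Local norms}
Solutions and sources will be measured in the norms
\[
\|f\|_\cX^2=\frac12\sum_j\|(1-iz)^{-1}f_j\|_{L^2}^2,\qquad\|F\|_\cY^2=\frac12\sum_j\|(1-iz)F_j\|_{L^2}^2.
\]
We also need the space $\cY_+$ of those $F$ such that $F_j=F'_j+\gamma_j(1-iz)^{-1}$, with $F'\in\cY$ and $(\gamma_j)\in\ell^2$. The Fourier transform $F\mapsto(\widehat{F_j}(E))_j$ identifies $\cY$ with $H^1_0(\R_+,\ell^2)$ and $\cY_+$ with $H^1(\R_+,\ell^2)$. By Cauchy's formula,
\begin{equation}\label{eq:pairing}
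|\langle f,F\rangle_1|\lesssim\|f\|_\cX\|F\|_{\cY_+}.
\end{equation}

\begin{lemma}\label{lem:norms}
For $f,F\in\dot H^1$, we have
\begin{gather}
\|f/a\|_1\lesssim\|f\|_\cX,\qquad\|(f-f(0))/a\|_1\lesssim\|f\|_3,\label{eq:X}\\
\|F\|_\cY\lesssim\|aF\|_1,\qquad\|F\|_{\cY_+}\lesssim\|F\|_1+\|a(\Lambda+1)F\|_1.\label{eq:Y}
\end{gather}
In particular $S^{-2}\subset\cY$, and $\|Vf\|_\cY+\|V\bar f\|_\cY\lesssim\|f/a\|_1\lesssim\|f\|_\cX$ for $V\in S^{-2}$.
\end{lemma}

\begin{proof}
We have $2l_n'=-l_n-2\sum_{m<n}l_m$. Moreover, by the Cauchy--Schwarz inequality,
\[
\sum_m(m+1)\Big(\sum_{n\ge m}|\tilde\varphi_n|\Big)^2\lesssim\sum_m\sum_{n\ge m}(n+1)^2|\tilde\varphi_n|^2=\sum_n(n+1)^3|\tilde\varphi_n|^2.
\]
Hence $\|\partial_y\varphi\|_1\lesssim\|\varphi\|_3$. Since $\|\partial_z\varphi\|_1\le\|\varphi\|_3$ and $y/a,z/a\in S^0$, we obtain
\begin{equation}\label{eq:Lambda}
\|\Lambda\varphi/a\|_1\lesssim\|\varphi\|_3.
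\end{equation}
By density, it suffices to prove \eqref{eq:X} when $f$ has finitely many levels and $\widehat{f_j}\in C_c^\infty(0,\infty)$. We may even assume this for the function $g$ defined by $g_j=f_j/(1-iz)$, as $C_c^\infty$ is dense in $H^1_0$. With $\varphi=(-\Delta)^{-1}g$ we have $f=g-\Lambda\varphi$ and $\|\varphi\|_3=\|g\|_1=\|f\|_\cX$, which gives the first inequality. For the second one, write $f-f(0)=\int_0^1\Lambda f^r\,dr/r$ with $f^r=f(ry,rz)$, and use \eqref{eq:Lambda} together with $\|f^r\|_3=r^{1/2}\|f\|_3$.

The dual of Hardy's inequality gives $\|F\|_{-1}\lesssim\||a|^{1/2}F\|_{L^2}\lesssim\|aF\|_1$. The operator $\Lambda+1$ acts on $\widehat{F_j}$ as $-E\partial_E$, so that $\sum_j\|\partial_E\widehat{F_j}\|^2_{L^2(\R_+)}$ is a multiple of $\|(\Lambda+1)F\|_{-1}^2$. This proves the second inequality of \eqref{eq:Y}. Finally,
\[
\|(\Lambda+1)F\|_{-1}\le\|y\partial_yF\|_{-1}+\|\partial_z(zF)\|_{-1}\lesssim\|a\nabla F\|_{L^2}+\|zF\|_1\lesssim\|aF\|_1,
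\]
and $\|F\|_{-1}<\infty$ means that $\widehat{F_j}/E\in L^2$, which forces $\widehat{F_j}(0)=0$.
\end{proof}

\subsection{The lowest level}
The space $\Pi\dot H^1$ is the Hardy space of holomorphic functions of $a$ in $\{\Re a>1\}$. We identify such functions with their boundary values at $y=0$, and note that $D=-\partial_a$ on them. The conformal map $w=1-2/a$ onto the unit disc provides the orthogonal basis
\[
e_k=a^{-1}w^k,\qquad\|e_k\|_1^2=\pi/2,\qquad k\in\N,
\]
which satisfies
\begin{equation}\label{eq:jacobi}
2De_k=(2k+1)e_k-(k+1)e_{k+1}-ke_{k-1}.
\end{equation}
The completion of $\Pi\dot H^1$ for the norm of $\cX$ is $\cX_0=\{h:h/a\in\Pi\dot H^1\}$. We expand its elements as $h=\sum_k[h]_ke_k$. Since $1/a=(1-w)/2$, the norm $\|h\|_\cX^2$ is a multiple of $\sum_k|[h]_k-[h]_{k-1}|^2$, where $[h]_{-1}=0$. The constant function $1$ belongs to $\cX_0$, and $[1]_k=2$ for all $k$.

We define the operator $T$ and the numbers $\mu_k$ by
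\[
Te_k=\frac{e_k}{k+1},\qquad(1-2T)e_k=\mu_ke_k,\qquad\mu_k=\frac{k-1}{k+1}.
\]

\begin{lemma}\label{lem:T}
For $h\in\cX_0$, we have
\begin{gather}
(h,|a|^{-2}e_k)=\frac{\pi[h]_k}{4(k+1)},\qquad\Pi(2|a|^{-2}h)=DTh,\qquad\Pi(2a^{-2}\bar h)=\overline{[h]_0}\,De_0,\label{eq:toeplitz}\\
DTh=\frac{2h}{1+z^2}-\frac{Th}{1+iz}\quad\text{on }\{y=0\},\qquad\|Th\|_1+\|DTh\|_\cY\lesssim\|h\|_\cX,\label{eq:DT}\\
\|h\|_\cX\lesssim\|(1-2T)h\|_\cX+|[h]_1|,\qquad\|h\|_\cX\lesssim\|Dh\|_1+\min(|[h]_0|,|[h]_1|).\label{eq:coercive}
\end{gather}
\end{lemma}

\begin{proof}
The Jacobian of $w$ is $4|a|^{-4}$. This gives the first identity of \eqref{eq:toeplitz}, and the other two follow by testing against $e_k$. One checks on the basis that $(a-2)Th=2\int_2^ah(a')\,da'/a'$, and differentiation gives the identity in \eqref{eq:DT}. The discrete Hardy inequality reads $\sum_k|[h]_k|^2(k+1)^{-2}\lesssim\|h\|_\cX^2$. It implies the bounds in \eqref{eq:DT}, and also the first bound in \eqref{eq:coercive} because $\mu_k^{-1}=1+2/(k-1)$. By Hardy's inequality on the line, the distance in $\cX_0$ from $h$ to the constants is $O(\|Dh\|_1)$. As $[1]_0=[1]_1=2$, the last bound follows.
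\end{proof}

\subsection{Travelling waves and the rescaled equation}\label{subsect:waves}
Let $\eps\ne0$ be a small real number. For $c\in\R$ we set
\[
L_c=\eps^{-1}(-\Delta-D)+cD,\qquad N(u)=|u|^2u,\qquad N'(u)g=2|u|^2g+u^2\bar g.
\]
On the level $j$, the operator $L_c$ acts as $v_jD$ with $v_j=(1-d_j)/\eps+cd_j$. For $c\in[\frac12,2]$, this speed equals $c$ on the lowest level, and $|v_j|\ge1/(2|\eps|)$ on all the others. We shall study the equation
\begin{equation}\label{eq:main}
i\partial_tu=L_0u-N(u).
\end{equation}
A solution of \eqref{eq:main} gives a solution of \eqref{eq:NLS} through
\begin{equation}\label{eq:back}
U(t,y,z)=\begin{cases}|\eps|^{1/2}\,u(|\eps|t,y,z-t)&\text{if }\eps>0,\ \sigma=-1,\\[2pt]
|\eps|^{1/2}\,\overline{u(|\eps|t,y,t-z)}&\text{if }\eps<0,\ \sigma=1.\end{cases}
\end{equation}

In the variables $a,\bar a$, we have $-\Delta-\beta D=-4y\partial_a\partial_{\bar a}-(1-\beta)\partial_a-(1+\beta)\partial_{\bar a}$. Since $a+\bar a-2y=2$, it follows that
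\[
(-\Delta-\beta D)\,a^{\gamma-1}\bar a^{-\gamma}=(1-\beta^2)|a|^{-2}a^{\gamma-1}\bar a^{-\gamma},\qquad\gamma=\frac{1-\beta}2.
\]
We take $\beta=1-\eps c$, so that $\gamma=\eps c/2$. For $\zeta\in\C\setminus\{0\}$, $p\in\R$ and $c\in[\frac12,2]$, we define
\[
\Gamma_c(y,z)=\sqrt{2c(1-\gamma)}\,(y-iz)^{\gamma-1}(y+iz)^{-\gamma},\qquad q=q_{\zeta,p,c}=\zeta\,\Gamma_c(y+|\zeta|^2,z-p).
\]
Then $L_cq=N(q)$ and $|\eps|^{1/2}q_{1,0,c}=Q_\beta$. The derivative of $q$ with respect to $(\zeta,p)$ in the direction $(\xi,\nu)\in\C\times\R$ is
\begin{equation}\label{eq:Z}
Z[\xi,\nu]=\big(\xi\,\Gamma_c+2\Re(\bar\zeta\xi)\,\zeta\,\partial_y\Gamma_c-\nu\zeta\,\partial_z\Gamma_c\big)(y+|\zeta|^2,z-p).
\end{equation}
With $\lambda=|\zeta|$, the map $f^\natural(y,z)=\bar\zeta f(\lambda^2y,p+\lambda^2z)$ is unitary on $\dot H^1$ and sends $q_{\zeta,p,c}$ to $q_{1,0,c}$. It preserves the levels and the quadratic form $\langle f,Df\rangle$. Hence, differentiating $L_cq=N(q)$ and $\langle q,Dq\rangle$, we get
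\begin{equation}\label{eq:kernel}
L_cZ[\xi,\nu]=N'(q)Z[\xi,\nu],\qquad\langle Z[\xi,\nu],Dq\rangle=0.
\end{equation}

We denote by $q^0$ and $Z^0$ the functions obtained by setting $\gamma=0$. For $\zeta=1$ and $p=0$,
\begin{equation}\label{eq:Z0}
q^0=\sqrt{2c}\,e_0,\qquad Z^0[\xi,\nu]=\sqrt{2c}\,\big(\xi e_0-(2\Re\xi+i\nu)De_0\big),
\end{equation}
and by \eqref{eq:toeplitz},
\begin{equation}\label{eq:lin0}
cDh-\Pi N'(q^0)h=cD(1-2T)h-c\,\overline{[h]_0}\,De_0,\qquad h\in\cX_0.
\end{equation}
The function $q-q^0$ is homogeneous of degree $-1$ in $(y+1,z)$, so $\Lambda+1$ acts on it as $-\partial_y$. Therefore, by \eqref{eq:Y},
\begin{equation}\label{eq:qclose}
q-q^0=O(\eps),\qquad Z[\xi,\nu]-Z^0[\xi,\nu]=O\big(\eps(|\xi|+|\nu|)\big)\qquad\text{in }S^{-1}\text{ and in }\cY_+.
\end{equation}

\section{Local energy decay}\label{sect:linear}

\subsection{The free evolution}
Let $\ell(\omega)=\log(2+1/|\omega|)$. For $\psi\in L^2(I)$, with $I$ a bounded interval, we set $\|\psi\|_{\log}=\|\ell\widehat\psi\|_{L^2(\R)}$, where $\psi$ is extended by zero. This quantity is finite. We consider sources on $I$ which are given with a decomposition
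\[
P=F+\psi(t)G+f,\qquad\src P=\|F\|_{L^2\cY}+\|\psi\|_{\log}\|G\|_{\cY_+}+\|f\|_{L^1\dot H^1},
\]
where $G$ does not depend on time.

The outgoing inverse of $D-\omega$ on the line is
\[
R(\omega)F(z)=i\int_{-\infty}^ze^{i\omega(z-z')}F(z')\,dz'.
\]
It satisfies
\begin{equation}\label{eq:R}
\|R(\omega)F\|_{L^\infty}\le\|F\|_{L^1},\qquad\|R(\omega)F\|_{L^\infty}\le2|\omega|^{-1}\|\partial_zF\|_{L^1}\quad\text{if }F(-\infty)=0.
\end{equation}
For $e_0=(1-iz)^{-1}$ the integral is improper. Splitting it at $-1/|\omega|$ and at $0$, we find
\begin{equation}\label{eq:Re0}
R(\omega)e_0=e^{i\omega z}\ell(\omega)+O\big(\log(2+|z|)\big),\qquad0<|\omega|\le1.
\end{equation}

\begin{lemma}\label{lem:free}
Let $L$ act as $v_jD$ on a set of levels, with $|v_j|\ge v\ge\frac12$. If $g$ has only these levels and solves $i\partial_tg=Lg+P$ for $t\ge0$, then
\[
\|g\|_{L^2(\R_+,\cX)}\lesssim v^{-1/2}\big(\|g(0)\|_1+\src P\big),\qquad
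\|g(t)\|_1\le\|g(0)\|_1+\|f\|_{L^1\dot H^1}+Cv^{-1/2}\src P.
\]
\end{lemma}

\begin{proof}
We have $\iint|g_j(z-v_jt)|^2(1+z^2)^{-1}dz\,dt=\pi|v_j|^{-1}\|g_j\|_{L^2}^2$. This gives the contributions of $g(0)$ and $f$ to the first estimate. By duality and \eqref{eq:pairing}, it also gives the second estimate. If $v_j>0$, the contribution of $F+\psi G$ to $g_j$ has Fourier transform in time
\[
-v_j^{-1}R(\omega/v_j)\big(\widehat{F_j}(\omega)+\widehat\psi(\omega)G_j\big).
\]
We bound it using \eqref{eq:R}, \eqref{eq:Re0} and $\ell(\omega/v_j)\lesssim v_j^{1/2}\ell(\omega)$. If $v_j<0$ one integrates from $+\infty$ instead.
\end{proof}

\subsection{Resolvent estimate on the lowest level}
In this subsection, $\|\cdot\|_\cX$ also denotes the weighted norm of an arbitrary function on the line.

\begin{lemma}\label{lem:resolvent}
Let $\omega\in\R\setminus\{0\}$, $h\in\cX_0$ and $\alpha_0,\alpha_1\in\C$. Define $\varphi$ by
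\[
h=R(\omega)\big(2DTh+\alpha_0e_0+\alpha_1De_0\big)+\varphi.
\]
\begin{itemize}
\item[(i)] If $|\omega|$ is large enough, then $\|h\|_\cX\lesssim\|\varphi\|_\cX+|\omega|^{-1}(|\alpha_0|+|\alpha_1|)$.
\item[(ii)] If $|\omega|\le\Omega$, then $\|h\|_\cX+\ell(\omega)|\alpha_0|+|\alpha_1|\le C_\Omega\big(\|\varphi\|_\cX+|[h]_0|+|[h]_1|\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $V=4/(1+z^2)$. By \eqref{eq:DT} and the second bound in \eqref{eq:R}, we have $h=R(\omega)Vh+\varphi_1$ with
\[
\|\varphi_1\|_\cX\lesssim\|\varphi\|_\cX+|\omega|^{-1}(\|h\|_\cX+|\alpha_0|+|\alpha_1|).
\]
The function $h-\varphi_1$ vanishes at $-\infty$ and solves $(D-\omega-V)(h-\varphi_1)=V\varphi_1$. As $V$ is real, it is bounded by $\|V\varphi_1\|_{L^1}\lesssim\|\varphi_1\|_\cX$. This proves (i).

(ii) Suppose that there is a sequence along which the left-hand side equals $1$, while $\varphi$, $[h]_0$ and $[h]_1$ tend to $0$. We may assume that $\omega$, $\alpha_0$, $\ell(\omega)\alpha_0$ and $\alpha_1$ converge. By \eqref{eq:DT}, the functions $R(\omega)(2DTh+\alpha_1De_0)$ are bounded in $L^\infty\cap H^1_{\rm loc}$, hence relatively compact for $\|\cdot\|_\cX$. The functions $\alpha_0R(\omega)e_0$ converge for this norm, by \eqref{eq:Re0} if $\omega\to0$. So we may assume that $h$ converges in $\cX_0$. We keep the same letters for the limits, which satisfy $[h]_0=[h]_1=0$.

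\emph{The case $\omega=0$.} Let $m$ be the limit of $\ell(\omega)\alpha_0$. Then $h=R(0)(2DTh+\alpha_1De_0)+m$, so the function $(1-2T)h-\alpha_1e_0$ is constant. Its coefficient of index $1$ vanishes, so this constant is $0$. Hence $h=0$ and $\alpha_1=0$, and then $m=0$. This is a contradiction.

\emph{The case $\omega\ne0$.} Now $D(1-2T)h=\omega h+\alpha_0e_0+\alpha_1De_0$. If $h=0$ then $\alpha_0=\alpha_1=0$, which is excluded. Put $x_k=\mu_k[h]_k$, $s_k=(k+1)(x_{k+1}-x_k)$ and $\omega_k=2\omega/\mu_k$. By \eqref{eq:jacobi},
\begin{equation}\label{eq:recursion}
x_1=0,\qquad s_k-s_{k-1}=-\omega_kx_k\quad(k\ge2).
\end{equation}
The sequence is determined by $x_2$, and after multiplying $h,\alpha_0,\alpha_1$ by a scalar we have $x_2=1$. Then all $x_k$ are real, so that $h(-z)=\overline{h(z)}$. The formula $h=R(\omega)(2DTh+\alpha_1De_0)+\alpha_0R(\omega)e_0$ shows that $h\in L^2(-\infty,0)$: use Hardy's inequality for the first term and an integration by parts for the second. By symmetry $h\in L^2_+$, that is, $(x_k)\in\ell^2$.

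If $\omega<0$, then \eqref{eq:recursion} shows that $x_k$ increases, a contradiction. Let $\omega>0$. For a finitely supported sequence $\chi_k$, summation by parts gives
\[
\sum_k(k+1)(\chi_{k+1}x_{k+1}-\chi_kx_k)^2=\sum_{k\ge2}\omega_k\chi_k^2x_k^2+\sum_k(k+1)(\chi_{k+1}-\chi_k)^2x_kx_{k+1}.
\]
Taking cutoffs $\chi_k=\chi(k/n)$ with $n\to\infty$, we find $\sum s_k^2/k<\infty$. Now set
\[
J_k=s_k^2+\omega_k(k+1)x_kx_{k+1}=s_k^2+\omega_kx_ks_k+\omega_k(k+1)x_k^2.
\]
For large $k$, it is comparable to $s_k^2+kx_k^2>0$, so $\sum J_k/k<\infty$. On the other hand, \eqref{eq:recursion} gives, for large $k$,
\[
J_k-J_{k-1}=\omega_kx_k^2+(\omega_k-\omega_{k-1})kx_kx_{k-1}\ge-Ck^{-2}J_{k-1}.
\]
Therefore $\liminf J_k>0$, which is again a contradiction.
\end{proof}

\subsection{The linearized evolution}

\begin{proposition}\label{prop:decay}
Let $c\in[\frac12,2]$, let $I$ be a compact interval and let $h\in C(I,\Pi\dot H^1)$ solve
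\[
i\partial_th=cD(1-2T)h+\alpha_0(t)e_0+\alpha_1(t)De_0+P.
\]
Assume that $|[h]_0|+|[h]_1|\le r(t)$ and $|\alpha_0|+|\alpha_1|\le C_0\|h\|_\cX+r(t)$ on $I$. Then
\[
\|h\|_{L^2\cX}+\|\alpha_0\|_{\log}+\|\alpha_1\|_{L^2}\le C\big(\sup_I\|h\|_1+\|r\|_{L^2}+\src P\big),
\]
where $C$ depends only on $C_0$.
\end{proposition}

\begin{proof}
Extend all functions by zero outside $I$. This creates two Dirac sources at the ends of $I$, which we treat as initial data in Lemma \ref{lem:free}. Taking the Fourier transform in time, we get
\[
\widehat h=R(\omega/c)\big(2DT\widehat h-c^{-1}\widehat\alpha_0e_0-c^{-1}\widehat\alpha_1De_0\big)+\widehat\varphi,\qquad\|\varphi\|_{L^2\cX}\lesssim\sup_I\|h\|_1+\src P.
\]
We use Lemma \ref{lem:resolvent}~(ii) for $|\omega|\le\Omega$ and (i) for $|\omega|>\Omega$, and obtain
\[
\|h\|_{L^2\cX}+\|\ell\widehat\alpha_0\|_{L^2(-\Omega,\Omega)}\le C_\Omega\big(\|\varphi\|_{L^2\cX}+\|r\|_{L^2}\big)+C\Omega^{-1}\big(\|\alpha_0\|_{L^2}+\|\alpha_1\|_{L^2}\big).
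\]
We conclude by using the assumption on $\alpha_0,\alpha_1$ and fixing $\Omega$ large.
\end{proof}

\section{Modulation analysis}\label{sect:modulation}

We use five positive constants, chosen in the following order: $\delta$ is small, $K$ is large, and $\kappa$, $b_0$, $\eps_0$ are small. Each of them may depend on the preceding ones. We assume $0<|\eps|\le\eps_0$. \emph{Unless otherwise stated, implicit constants depend neither on these five constants nor on $\eps$.}

\subsection{Decomposition of the solution and of its time derivative}
By \eqref{eq:Z0}, the differential of $(\zeta,p,c)\mapsto q^0$ at $(1,0,c)$ is an isomorphism onto $\C e_0+\C e_1$. In view of \eqref{eq:toeplitz}, the implicit function theorem therefore applies to the conditions
\begin{equation}\label{eq:orthorho}
u=q_{\zeta,p,c}+\rho,\qquad(\rho^\natural,|a|^{-2}e_0)=(\rho^\natural,|a|^{-2}e_1)=0,
\end{equation}
uniformly for small $\eps$. Let $\cU$ be the set of $u\in\dot H^1$ having such a decomposition with $c\in(\frac12,2)$ and $\|\rho\|_1$ less than a small absolute constant. This set is open. On it the decomposition is unique, since two waves which are close in $\dot H^1$ have close parameters, and $(\zeta,p,c)$ is a smooth function of $u$.

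For $u\in\cU\cap\dot H^3$, we write
\begin{equation}\label{eq:orthog}
W:=-i(L_cu-N(u))=Z[\xi,\nu]+g,\qquad h=\Pi g,\qquad\Im[h^\natural]_0=0,\quad[h^\natural]_1=0.
\end{equation}
By \eqref{eq:Z0} and \eqref{eq:qclose}, these conditions determine $(\xi,\nu)\in\C\times\R$. If $u$ solves \eqref{eq:main}, then
\[
W=\cD u,\qquad\text{where }\cD=\partial_t-c(t)\partial_z.
\]
We introduce the quantities
\[
\lambda=|\zeta|,\qquad b=\lambda|\xi|,\qquad\cG^2=\|g^\perp\|_1^2+\langle(1-2T)h^\natural,h^\natural\rangle_1+\pi|[h^\natural]_0|^2.
\]
Since $\mu_0=-1$ and $\frac13\le\mu_k\le1$ for $k\ge2$, we have $\frac13\|g\|_1^2\le\cG^2\le\|g\|_1^2$.

The map $u\mapsto u^\natural$, combined with a rescaling of time by $\lambda^2$, is a symmetry of \eqref{eq:main}. It leaves $c$, $b$, $\nu$, $\|\rho\|_1$ and $\lambda^2\cG$ unchanged. So at any given time we may normalize to $\zeta=1$, $p=0$. In the rest of this section we assume that, at the time considered,
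\begin{equation}\label{eq:hyp}
\zeta=1,\qquad p=0,\qquad\|\rho\|_1\le\kappa,\qquad0<b\le2b_0,\qquad\|g\|_1\le30Kb^{3/2}.
\end{equation}

\subsection{Estimates at fixed time}

\begin{lemma}\label{lem:static}
Under assumption \eqref{eq:hyp}, we have
\[
\|\rho/a\|_1+\|\rho\|_3+|\nu|\lesssim b,\qquad\|\rho\|_M^2\lesssim\kappa Kb^{3/2},\qquad|[h]_0|\lesssim b^2+|\eps|\|g\|_\cX.
\]
\end{lemma}

\begin{proof}
Write $Z=Z[\xi,\nu]$ and $\cN=N(q+\rho)-N(q)-N'(q)\rho$. Equation \eqref{eq:orthog} reads
\begin{equation}\label{eq:elliptic}
L_c\rho=N'(q)\rho+iZ+ig+\cN,
\end{equation}
and $\|\cN\|_1\lesssim\|\rho\|_M^2\lesssim\kappa\|\rho\|_3$ by \eqref{eq:sobolev}. Let $m=\|\rho/a\|_1+|\nu|+b$. As $\|g\|_1\le b$, we deduce
\[
\|\rho\|_3+|\eps|^{-1}\|\rho^\perp\|_3\lesssim m.
\]
Set $\rho_0=\Pi\rho+\rho^\perp(0)\in\cX_0$. By \eqref{eq:X}, $\|(\rho-\rho_0)/a\|_1\lesssim|\eps|m$. By \eqref{eq:orthorho} and \eqref{eq:toeplitz}, it follows that $[\rho_0]_0$ and $[\rho_0]_1$ are $O(\eps m)$. We now apply $\Pi$ to \eqref{eq:elliptic} and use \eqref{eq:Z0}, \eqref{eq:lin0} and \eqref{eq:qclose}. We find that
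\[
B=c(1-2T)\rho_0-\sqrt{2c}\,\nu e_0\qquad\text{satisfies}\qquad\|DB\|_1\lesssim b+(\kappa+|\eps|)m.
\]
Since $[B]_1=0$, the same bound holds for $\|B\|_\cX$ by \eqref{eq:coercive}. Looking at $[B]_0$, it holds for $|\nu|$. By \eqref{eq:coercive} again, it holds for $\|\rho_0\|_\cX$. Thus $m\lesssim b+(\kappa+|\eps|)m$, which proves the first estimate.

For the second one, let $\rho_E$ be the part of $\rho$ on which $E\le-\Delta<2E$, for $E$ dyadic. By \eqref{eq:sobolev}, $\|\rho_E\|_M\lesssim E^{1/2}\|\rho_E\|_1\le E^{1/2}\kappa$. The function $N'(q)\rho+iZ$ is $O(b)$ in $\cY_+$, and $H^1(\R_+,\ell^2)\subset L^\infty(\R_+,\ell^2)$. Hence \eqref{eq:elliptic} also gives
\[
\|\rho_E\|_M\lesssim b\min(1,E^{-1/2})+E^{-1/2}A,\qquad A=Kb^{3/2}+\|\rho\|_M^2.
\]
We sum, using the first bound for $E\le A/\kappa$ and the second one otherwise. This yields $\|\rho\|_M^2\lesssim\kappa A+b^2\log^2b$, and the second estimate follows.

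Finally we pair \eqref{eq:elliptic} with $\partial_zq=-Z[0,1]$. By \eqref{eq:kernel}, only $g$ and $\cN$ contribute, so that
\[
|\langle g,Dq\rangle|\lesssim\int|a|^{-3}|\rho|^2+\int|a|^{-2}|\rho|^3\lesssim\|\rho/a\|_1^2+\|\rho\|_{L^{60}}^3\lesssim b^2+\|\rho\|_{L^\infty}^{14/5}\lesssim b^2.
\]
By \eqref{eq:pairing} and \eqref{eq:qclose}, $\langle g,Dq\rangle=\langle h,q^0\rangle_1+O(\eps\|g\|_\cX)$. This bounds $\Re[h]_0=[h]_0$.
\end{proof}

\subsection{Evolution equations}
We consider solutions of \eqref{eq:main} which lie in all the spaces $H^s$. While such a solution stays in $\cU$, the parameters are smooth functions of time, and so is $g$ with values in $\dot H^1\cap\dot H^3$. A prime on a parameter denotes its time derivative.

\begin{lemma}\label{lem:evolution}
Let $\alpha=(\xi',\nu'-c')$. At a time when \eqref{eq:hyp} holds, we have $\|\cD\rho\|_1\lesssim Kb^{3/2}$ and
\begin{gather}
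|\zeta'-\xi|+|p'+c-\nu|+|c'|\lesssim b^2+|\eps|\|g\|_\cX+\|g^\perp\|_\cX,\label{eq:modulation}\\
i\partial_tg=L_0g-N'(q)g-iZ[\alpha]+F+f,\label{eq:g}
\end{gather}
where
\begin{equation}\label{eq:sources}
\|F\|_\cY\lesssim b^2,\qquad\|f\|_1\lesssim\kappa Kb^{5/2}+b^{7/10}\|g\|_\cX,\qquad|\alpha|\lesssim b^2+\|g\|_\cX.
\end{equation}
\end{lemma}

\begin{proof}
We have $\cD q=Z[\zeta',p'+c]+c'\partial_cq$, hence
\[
\cD\rho=g+Z[\xi-\zeta',\nu-p'-c]-c'\partial_cq.
\]
Let $m$ be the left-hand side of \eqref{eq:modulation}. Differentiating \eqref{eq:orthorho}, we get for $k=0,1$
\[
|(\cD\rho,|a|^{-2}e_k)|\lesssim(|\zeta'|+|p'+c|)\|\rho/a\|_1\lesssim(b+m)b.
\]
Moreover $|(g,|a|^{-2}e_k)|\lesssim|[h]_0|+\|g^\perp\|_\cX$. The invertibility used for \eqref{eq:orthorho} and Lemma \ref{lem:static} now give \eqref{eq:modulation}, and then the bound on $\cD\rho$. In particular $|\zeta'|+|p'+c|\lesssim b$.

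Applying $\cD$ to $iW=L_cu-N(u)$ gives $i\cD W=L_cW-N'(u)W+c'Du$. We insert $W=Z+g$, where $Z=Z[\xi,\nu]$. We then use \eqref{eq:kernel} and the identities $Dq=iZ[0,1]$ and $i\cD-L_c=i\partial_t-L_0$. By \eqref{eq:Z},
\[
\cD Z=Z[\xi',\nu']+c'\partial_cZ+Z_2,
\]
where $Z_2$ is bilinear in $(\xi,\nu)$ and $(\zeta',p'+c)$. In every term of $Z_2$ the function $\Gamma_c$ is differentiated in $y$ or $z$, so $Z_2=O(b^2)$ in $S^{-2}$. We obtain \eqref{eq:g} with
\[
F+f=-iZ_2-(N'(q+\rho)-N'(q))(Z+g)+c'(D\rho-i\partial_cZ).
\]
We put $-iZ_2$ and the terms of type $q\rho Z$ in $F$. They are $O(b^2)$ in $\cY$ by Lemmas \ref{lem:norms} and \ref{lem:static}. The remaining terms satisfy
\[
\|f\|_1\lesssim\|\rho\|_M^2\|Z+g\|_1+\|\rho\|_M\|g\|_\cX+b|c'|,
\]
which gives the stated bound, as $\|\rho\|_M\le b^{7/10}$.

The three conditions in \eqref{eq:orthog} have the form $\langle g,\psi\rangle_1=0$, where $\psi^\natural$ is a fixed element of $\C e_0+\C e_1$. Here $L_c\psi=cD\psi$ and $\cD\psi$ are bounded in $\cY_+$. Differentiating and using \eqref{eq:g}, we find $|\langle Z[\alpha],\psi\rangle_1|\lesssim\|g\|_\cX+\|F+f\|_1$. This bounds $\alpha$.
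\end{proof}

\section{Construction of the blow-up solutions}\label{sect:blowup}

\begin{definition}
A function $u\in\cU$ lying in all the spaces $H^s$ is \emph{well-prepared} if
\[
\|\rho\|_1\le\kappa/2,\qquad|c-1|\le1/4,\qquad0<b\le b_0,\qquad\cG\le K|\xi|^{3/2}\lambda^{-1/2}.
\]
\end{definition}

The last condition becomes weaker as $\lambda$ decreases. It will thus be enough to show that $\xi$ is almost constant and that $\cG$ is almost nonincreasing.

\subsection{Propagation over one step}

\begin{proposition}\label{prop:step}
Let $u$ solve \eqref{eq:main}, with $u(t_0)$ well-prepared. Denote by $\lambda_0,\xi_0,c_0$ the values of the parameters at $t_0$, and let $b=\lambda_0|\xi_0|$. Then $u$ exists and stays in $\cU$ on $[t_0,t_1]$, where $t_1=t_0+\delta\lambda_0/|\xi_0|$. On this interval, \eqref{eq:hyp} holds after normalization, and
\begin{gather}
|\xi-\xi_0|+|\zeta'-\xi_0|\lesssim\frac{K|\xi_0|}{|\log b|},\label{eq:stepxi}\\
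\int_{t_0}^{t_1}|c'|\,dt\le\frac b2,\qquad\int_{t_0}^{t_1}\|\cD\rho\|_1\,dt\lesssim Kb^{1/2},\label{eq:stepc}\\
\cG\le(1+\delta/10)\,K|\xi_0|^{3/2}\lambda_0^{-1/2}.\label{eq:stepG}
\end{gather}
\end{proposition}

\begin{proof}
We normalize so that $t_0=0$, $\zeta(0)=1$ and $p(0)=0$. Then $|\xi_0|=b$. Let $I=[0,t_*]\subset[0,\delta/b]$ be any interval on which $u$ exists, belongs to $\cU$ and satisfies
\begin{equation}\label{eq:bootstrap}
\|\rho\|_1\le\kappa,\quad|\zeta-1|\le\tfrac14,\quad|\xi-\xi_0|\le\tfrac b2,\quad|c-c_0|\le b,\quad\cG\le2Kb^{3/2}.
\end{equation}
Then \eqref{eq:hyp} holds at each time after normalization, and $u$ is bounded by Lemma \ref{lem:static}. We shall prove that $|\zeta-1|\lesssim\delta$ and that \eqref{eq:stepxi}--\eqref{eq:stepG} hold on $I$. These bounds strictly improve \eqref{eq:bootstrap}, so the proposition follows by continuity.

We pass to the frame $u(t,y,z-c_0t)$. In this frame $L_0$ is replaced by $L_{c_0}$ in \eqref{eq:g}, and $q$ is centered at $\tilde p=p+c_0t$. By \eqref{eq:modulation} and \eqref{eq:bootstrap},
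\begin{equation}\label{eq:slow}
|\zeta'|+|\tilde p'|\lesssim b,\qquad|\zeta-1|+|\tilde p|\lesssim\delta.
\end{equation}
The norms attached to different times of $I$ are therefore uniformly equivalent, and we use those of the time $0$. We set
\[
\cL=\|g\|_{L^2\cX}+\|\xi'\|_{\log}+\|\alpha\|_{L^2}<\infty,
\]
all time integrals being taken over $I$.

\smallskip
\emph{Local energy decay.} Let $q_*$ and $Z_*$ be the functions \eqref{eq:Z0} for $c=c_0$, and let $G=q_{1,0,c_0}-q_*$, so that $\|G\|_{\cY_+}\lesssim|\eps|$. By \eqref{eq:slow}, $q-q_*=O(\delta)$ in $S^{-1}$. By \eqref{eq:Z},
\[
Z[\alpha]=Z_*[\alpha]+\xi'G+O_\cY(\delta|\alpha|)+O_{\dot H^1}(b|\alpha|),
\]
where the last term accounts for the change from $c$ to $c_0$. By \eqref{eq:sources} and $t_*\le1/b$,
\begin{equation}\label{eq:integrated}
\|F\|_{L^2\cY}\lesssim b^{3/2},\qquad\|f\|_{L^1\dot H^1}+b\|\alpha\|_{L^1}\lesssim\kappa Kb^{3/2}+b^{1/5}\cL.
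\end{equation}
For $g^\perp$ we treat $N'(q)g$ as a source in $L^2\cY$. Lemma \ref{lem:free} gives
\begin{equation}\label{eq:perp}
\|g^\perp\|_{L^2\cX}\lesssim|\eps|^{1/2}(Kb^{3/2}+\cL).
\end{equation}
By Lemma \ref{lem:static} and \eqref{eq:slow}, $|[h]_0|+|[h]_1|\lesssim b^2+\delta\|g\|_\cX$. Using \eqref{eq:lin0} and \eqref{eq:perp}, we see that the projection of \eqref{eq:g} on the lowest level is
\[
i\partial_th=c_0D(1-2T)h-iZ_*[\alpha]+P,\qquad\src P\lesssim Kb^{3/2}+\delta\cL.
\]
Here $-iZ_*[\alpha]=\alpha_0e_0+\alpha_1De_0$, where $\alpha_0=-i\sqrt{2c_0}\,\xi'$ and $|\alpha_0|+|\alpha_1|$ is comparable to $|\alpha|$. By \eqref{eq:sources}, Proposition \ref{prop:decay} applies with $r=C(b^2+\delta\|g\|_\cX+\|g^\perp\|_\cX)$. It gives $\cL\lesssim Kb^{3/2}+\delta\cL$. As $\delta$ is small, we conclude that
\begin{equation}\label{eq:decay}
\cL\lesssim Kb^{3/2},\qquad\|g^\perp\|_{L^2\cX}\lesssim|\eps|^{1/2}Kb^{3/2}.
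\end{equation}

\smallskip
\emph{The parameters.} Let $\chi$ be the indicator function of $[0,1/b]$. Splitting at $|\omega|=b^{1/2}$, we find $\|\widehat\chi/\ell\|_{L^2}\lesssim b^{-1/2}/|\log b|$. Hence
\[
|\xi(t_*)-\xi_0|=\Big|\int_I\xi'\chi\,dt\Big|\lesssim\|\xi'\|_{\log}\|\widehat\chi/\ell\|_{L^2}\lesssim\frac{Kb}{|\log b|}.
\]
This also applies to any smaller value of $t_*$. Since $|\zeta'-\xi|\lesssim Kb^{3/2}$, we obtain \eqref{eq:stepxi}. By \eqref{eq:modulation} and \eqref{eq:decay}, $\int_I|c'|\,dt\lesssim(\delta+|\eps|^{1/2}K)b$. Together with the bound on $\cD\rho$ in Lemma \ref{lem:evolution}, this gives \eqref{eq:stepc}.

\smallskip
\emph{The energy.} Let $\varrho=K^{-1}+\kappa+b^{1/5}+|\eps|^{1/2}$. By Lemma \ref{lem:free}, \eqref{eq:integrated} and \eqref{eq:decay},
\[
\|g^\perp(t)\|_1\le\|g^\perp(0)\|_1+C\varrho Kb^{3/2}.
\]
For $h$ we use the operator $T_t$ adapted to the time $t$, defined by $(T_th)^\natural=Th^\natural$. Let $q^0_t$ and $Z^0_t$ be the functions $q^0$ and $Z^0$ for the parameters $(\zeta(t),\tilde p(t),c_0)$. Then \eqref{eq:qclose} holds for them with $|\eps|+b$ in place of $\eps$. By \eqref{eq:lin0}, Lemma \ref{lem:static} and \eqref{eq:decay},
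\[
i\partial_th=c_0D(1-2T_t)h-iZ_t^0[\alpha]+F_1+\Pi f,\qquad\|F_1\|_{L^2\cY_+}\lesssim\varrho Kb^{3/2}.
\]
We differentiate
\[
\langle(1-2T_t)h,h\rangle_1=\|h\|_1^2-\int\frac{4\lambda^2|h|^2}{(y+\lambda^2)^2+(z-\tilde p)^2}\,dy\,dz.
\]
The term $c_0D(1-2T_t)h$ does not contribute, because $D$ is self-adjoint. As $Z^0_t[\alpha]^\natural\in\C e_0+\C e_1$ and $\mu_1=0$, the next term contributes $O(|\alpha||[h^\natural]_0|)$. By \eqref{eq:slow} and Hardy's inequality, the derivative of the weight contributes $O(b\int|a|^{-2}|h|^2)=O(b\|h\|_\cX\|h\|_1)$. Therefore
\[
\Big|\frac d{dt}\langle(1-2T_t)h,h\rangle_1\Big|\lesssim|\alpha|(b^2+|\eps|\|g\|_\cX)+\|h\|_\cX\|F_1\|_{\cY_+}+\|h\|_1\|f\|_1+b\|h\|_\cX\|h\|_1.
\]
By \eqref{eq:integrated} and \eqref{eq:decay}, the integral of the right-hand side over $I$ is $O(\varrho K^2b^3)$. The same bound holds for $|[h^\natural]_0|^2$ by Lemma \ref{lem:static}. Thus $\cG(t)^2\le\cG(0)^2+C\varrho K^2b^3$. Since $\varrho$ is small compared with $\delta$, this proves \eqref{eq:stepG}.
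\end{proof}

\subsection{Well-prepared initial data}
When $\xi\ne0$, we let $\vartheta=\arg(-\xi/\zeta)\in(-\pi,\pi]$. This is the angle between the velocity of $\zeta$ and the direction of the origin.

\begin{lemma}\label{lem:data}
There is a family $u_\theta\in C_c^\infty(\Heis)$, $|\theta|\le3/4$, of well-prepared data which is continuous in every $H^s$ and bounded in $H^3$ uniformly in $\eps$. It satisfies
\[
\|\rho\|_1\le\kappa/4,\qquad|\zeta-1|+|c-1|\le1/8,\qquad|\xi|\ge b_0/4,\qquad|\vartheta-\theta|\le1/8.
\]
\end{lemma}

\begin{proof}
In this proof $b=b_0/2$, $\xi_\theta=-be^{i\theta}$ and $\nu_\theta=2\Im\xi_\theta$. We take $q^0$ and $Z^0=Z^0[\xi_\theta,\nu_\theta]$ at the parameters $(1,0,1)$. By \eqref{eq:Z0}, $Z^0$ vanishes at $a=2$. Set
\[
B=\sqrt2\Big(-i\xi_\theta\log\frac a{a+b^{-1}}+\frac{\nu_\theta-2i\Re\xi_\theta}a\Big)+\frac{m}{1+b^{5/4}a},
\]
where $m=O(b|\log b|)$ is chosen so that $B$ vanishes at $a=2$. Direct computation and \eqref{eq:coercive} give
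\[
\|DB-iZ^0\|_1\lesssim b^{3/2},\qquad[B]_0=0,\qquad|[B]_1|\lesssim b^2,\qquad\|B\|_1\lesssim b^{1/3},\qquad\|B\|_\cX\lesssim b.
\]
Let $\rho_\theta=\sum_{k\ge2}\mu_k^{-1}[B]_ke_k$, so that $(1-2T)\rho_\theta=B-[B]_1e_1$. By Lemma \ref{lem:T}, $\|\rho_\theta\|_1\lesssim b^{1/3}$ and $\|\rho_\theta\|_\cX+\|\rho_\theta\|_3\lesssim b$. The terms of $N(q^0+\rho_\theta)$ which are quadratic or cubic in $\rho_\theta$ are bounded in $\dot H^1$ by
\[
C\|\rho_\theta\|_M\|\rho_\theta\|_\cX+C\|\rho_\theta\|_M^2\|\rho_\theta\|_1\lesssim b^{5/3}.
\]
By \eqref{eq:lin0}, the function $v=q^0+\rho_\theta$ thus satisfies $\|Dv-\Pi N(v)-iZ^0\|_1\lesssim b^{3/2}$.

Let $\chi$ be the spectral projector of $-\Delta$ on a compact subset of $(0,\infty)$. We take this subset so large that, for all $\theta$,
\[
\|v-\chi v\|_1+\|v-\chi v\|_3+\|N(v)-\chi N(v)\|_1\le b^2.
\]
It does not depend on $\eps$. We define
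\[
u_\theta=\chi v+L_1^{-1}\chi N(v)^\perp.
\]
The second term tends to $0$ in every $H^s$ as $\eps\to0$. For $\eps_0$ small we therefore have, in $\dot H^1$,
\[
u_\theta=q_{1,0,1}+\rho_\theta+O(b^2),\qquad L_1u_\theta-N(u_\theta)=Dv-\Pi N(v)+O(b^2).
\]
As $\rho_\theta$ satisfies the conditions \eqref{eq:orthorho}, the parameters of $u_\theta$ are $(1,0,1)+O(b^2)$. Hence $W=Z[\xi_\theta,\nu_\theta]+O(b^{3/2})$, and $|\xi-\xi_\theta|+\|g\|_1\lesssim b^{3/2}$. Since $K$ is large, all the required inequalities hold with room to spare. For fixed $\eps$ they are stable under small perturbations in $H^3$. They thus persist after multiplying $u_\theta$ by a smooth cutoff at a large enough scale, independent of $\theta$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:profile}}

\subsubsection{Iteration}
Let $u$ be the solution of \eqref{eq:main} with datum $u_\theta$. We set $t_0=0$ and $t_{j+1}=t_j+\delta\tau_j$, where $\tau_j=\lambda(t_j)/|\xi(t_j)|$. Suppose that $u(t_j)$ is well-prepared and that $\vartheta_j=\vartheta(t_j)$ lies in $[-1,1]$. By \eqref{eq:stepxi}, and since $K/|\log b_0|\le\delta^2$,
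\[
\frac{\zeta(t_{j+1})}{\zeta(t_j)}=1-\delta e^{i\vartheta_j}+O(\delta^2),\qquad\frac{\xi(t_{j+1})}{\xi(t_j)}=1+O(\delta^2).
\]
As $\cos1>1/2$, it follows that
\begin{gather}
\lambda(t_{j+1})\le(1-\tfrac\delta2)\lambda(t_j),\qquad b(t_{j+1})\le(1-\tfrac\delta3)b(t_j),\qquad\tfrac12\tau_j\le\tau_{j+1}\le(1-\tfrac\delta3)\tau_j,\label{eq:geometric}\\
\vartheta_{j+1}=\vartheta_j+\delta\sin\vartheta_j+O(\delta^2).\label{eq:angle}
\end{gather}
The quantity $|\xi|^{3/2}\lambda^{-1/2}$ is multiplied by at least $1+\delta/5$. By \eqref{eq:stepG}, the condition on $\cG$ holds again at $t_{j+1}$. By \eqref{eq:stepc} and \eqref{eq:geometric}, the total variations of $c$ and of $\|\rho\|_1$ since the time $0$ are $O(Kb_0^{1/2}/\delta)$. So $u(t_{j+1})$ is well-prepared. The construction can thus be continued as long as $|\vartheta_j|\le1$.

\subsubsection{Choice of the initial angle}
Let $\Theta_\pm$ be the set of $\theta\in[-\frac34,\frac34]$ for which $\pm\vartheta_j>1/2$ at some step of the construction. By \eqref{eq:angle}, once $\pm\vartheta_j>1/2$ this quantity increases until the construction stops. Hence $\Theta_+$ and $\Theta_-$ are disjoint, and $\pm\frac34\in\Theta_\pm$.

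These sets are open. Indeed, let $j$ be the first index with $|\vartheta_j|>1/2$. By continuous dependence on the data, the construction reaches the step $j$ for nearby values of $\theta$, and $\vartheta_j$ is continuous there. By connectedness, some $\theta$ belongs to neither set. For this $\theta$ we have $|\vartheta_j|\le1/2$ for all $j$, and the construction never stops.

\subsubsection{The singularity}
We fix this value of $\theta$. By \eqref{eq:geometric}, the times $t_j$ increase to a limit $t_\infty\le3\tau_0\lesssim1/b_0$, and $\lambda(t)\to0$ as $t\to t_\infty$. We have $u^\natural=q_{1,0,c}+\rho^\natural$, where $\rho^\natural$ is small in $L^\infty$ by Lemma \ref{lem:static}. It is also small in $\dot H^1$, so a fixed spectral window of $-\Delta$ carries a fixed part of $\|u^\natural\|_1$. Therefore
\[
\|u(t)\|_{L^\infty}\gtrsim\lambda(t)^{-1},\qquad\|u(t)\|_{s'}\ge C_{s'}^{-1}\lambda(t)^{1-s'}\quad(s'>1).
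\]
In particular $t_\infty$ is the lifespan of $u$.

By \eqref{eq:stepc}, $c'$ and $\|\cD\rho\|_1$ are integrable on $[0,t_\infty)$, and $p'$ is bounded by \eqref{eq:modulation}. So $c$ and $p$ have limits $c_\infty$ and $p_\infty$, and $\rho$ converges in $\dot H^1$. Consequently $u(t)-q_{\zeta(t),p(t),c_\infty}$ converges in $\dot H^1$.

For the rate, we let constants depend on $\delta$, $K$ and $b_0$. By \eqref{eq:geometric}, $|\log b(t_j)|\gtrsim j+1$. Then \eqref{eq:stepxi} gives $\big|\log|\xi(t_j)|\big|\lesssim\log(j+2)$. For $t\in[t_j,t_{j+1}]$ and $j$ large, $t_\infty-t$ is comparable to $\tau_j$, $|\log\tau_j|$ is comparable to $j$, and $\lambda(t)$ is comparable to $|\xi(t_j)|\tau_j$. Hence
\[
\lambda(t)=(t_\infty-t)\,|\log(t_\infty-t)|^{O(1)}.
\]

\subsubsection{Return to the original equation}
We may assume $1<s<2$. Take $\eps$ of the sign of $-\sigma$, define $U$ by \eqref{eq:back}, and apply the scaling \eqref{eq:scaling} with $\hbar=|\eps|^{1/s}$. We obtain a solution of \eqref{eq:NLS} with datum $U_0\in C_c^\infty(\Heis)$. Since $\|u_\theta\|_{H^3}$ and $t_\infty$ are bounded independently of $\eps$,
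\[
\|U_0\|_{H^s}\le C|\eps|^{1/2}\hbar^{1-s}=C|\eps|^{\frac1s-\frac12},\qquad T_*=\hbar^2|\eps|^{-1}t_\infty\le C|\eps|^{\frac2s-1}.
\]
Both quantities tend to $0$ with $\eps$, which proves Theorem \ref{thm:main}. Finally, $|\eps|^{1/2}q_{1,0,c_\infty}=Q_\beta$ with $\beta=1-\eps c_\infty$, and $\overline{Q_\beta(x,-z)}=Q_\beta(x,z)$. The description of the singularity obtained above is therefore that of Theorem \ref{thm:profile}.\qed

\end{document}
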